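\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Distribution of Fourier coefficients of cusp forms]{On the distribution of Fourier coefficients of cusp forms for generic Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F30 (primary), and 32G15 (secondary)}

\begin{abstract}
The Fourier coefficients of a cusp form for a non-arithmetic Fuchsian group are expected to be normally distributed. We prove that this holds for Weil--Petersson random hyperbolic surfaces in the limit of large genus. More precisely, given $q_0$, we show for almost every sufficiently tangle-free group that the first $q_0$ even absolute moments of the coefficients exist and are exactly Gaussian, for all holomorphic cusp forms of even weight $k\geq4$. The proof averages over quasiconformal deformations and rests on a count of the additive relations between values of Eichler integrals.
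\end{abstract}
\maketitle

\section{Introduction}
The statistics of the Fourier coefficients of cusp forms is a classical topic in number theory. For congruence groups it is governed by the Hecke operators: the coefficients of an eigenform are multiplicative, and at the primes they follow the Sato--Tate law. Most Fuchsian groups have no Hecke operators, and here one expects the coefficients to look like samples of a normal random variable. Evidence for this comes from the computations of Hejhal and Arno \cite{HA}, \cite{Hej} with Maass forms on Hecke triangle groups. In this paper we confirm the Gaussian prediction for holomorphic forms on random surfaces of large genus (see Theorem \ref{moments} and Theorem \ref{random}).

\subsection{A toy example}
Put $e(x)=e^{2\pi\ii x}$ and consider the sum $M^{-1/2}\sum_{i\leq M}e(\nu x_i(t))$, where the points $x_i(t)$ depend smoothly on a parameter $t$. Let us average the $2q$th power of its modulus over $\nu\asymp N$ and over $t$, and let $N\to\infty$. A tuple of indices is then negligible unless the phase $\sum\pm x_i(t)$ and its gradient are both small somewhere. If this happens only when the terms cancel in pairs, then the moment is close to the Gaussian value $q!$. This mechanism goes back to Salem and Zygmund \cite{SZ}, and it was used by Bourgain \cite{Bou} for toral eigenfunctions.

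The $n$th Fourier coefficient is a sum of this kind, with the $x_i$ coming from an orbit of the group and $t$ varying in Teichm\"uller space. However it has $M\asymp n$ terms, while the number of parameters is fixed. We therefore have to control the additive relations between the points on all scales.

\subsection{The Fourier coefficients of cusp forms}
Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be discrete, torsion-free and cofinite, with a cusp of width one at $\infty$. For a cusp form $f\in\mathcal S_k(\Gamma)$ of even weight $k\geq4$ we write
$$f(z)=\sum_{n\geq1}\lambda_f(n)n^{(k-1)/2}e(nz).$$
Conjugating $\Gamma$ by a translation changes the arguments of the $\lambda_f(n)$, so we study their absolute values. Good \cite{Good} proved that
\begin{equation}\label{good}
\sum_{n\leq X}|\lambda_f(n)|^2=\sigma_f^2X+\sum_jc_jX^{s_j}+O_{f,\eps}(X^{2/3+\eps}),
\end{equation}
with finitely many real exponents $s_j<1$, where $\sigma_f$ is a positive multiple of the Petersson norm of $f$. For related results on Maass forms see Bernstein and Reznikov \cite{BR}. As far as we know, not even the order of magnitude of a higher moment has been determined for any non-arithmetic group. The Gaussian prediction says that $|\lambda_f(n)|^2/\sigma_f^2$ is distributed as the squared modulus of a standard complex normal variable. This is the exponential law, whose moments are $q!$.

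\subsection{Results for tangle-free groups}
We call $\Gamma$ {\it $R$-tangle-free} if any two elements which move the same point of $\HH$ a distance at most $R$ commute. This is a variant of a notion of Monk and Thomas \cite{MT}.

\begin{thm}\label{moments}
For every $q_0\geq1$ there is $R>0$ with the following property. In any Teichm\"uller space of hyperbolic surfaces with cusps, almost every $R$-tangle-free group $\Gamma$ satisfies
$$\lim_{X\to\infty}\frac1X\sum_{n\leq X}|\lambda_f(n)|^{2q}=q!\,\sigma_f^{2q},\qquad q=1,\ldots,q_0,$$
at every cusp, for all even $k\geq4$ and all $f\in\mathcal S_k(\Gamma)$.
\end{thm}

\begin{remark}
One cannot replace ``almost every'' by ``every''. Commutators in the principal congruence group $\Gamma(M)$ have trace $\equiv2\bmod M^2$, so $\Gamma(M)$ is $R$-tangle-free for large $M$. But for Ramanujan's $\Delta$ the sum with $q=2$ has order $X\log X$ by \cite{MS}.
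\end{remark}

\begin{remark}
Since the theorem holds for all $f$ at once, polarization gives the joint moments $\lambda_{f_1}\cdots\lambda_{f_q}\overline{\lambda_{f_{q+1}}\cdots\lambda_{f_{2q}}}$ of forms of the same weight. For orthogonal forms they are those of independent Gaussians. Furthermore the case $q_0=2$ gives $\sum_{n\leq X}|\lambda_f(n)|\asymp X$ for $f\neq0$, whereas for $\Delta$ this sum is $o(X)$ by \cite{EMS}.
\end{remark}

\subsection{Results for random surfaces}
Let $\mathbb P_{g,n_0}$ be the Weil--Petersson probability measure on the moduli space of hyperbolic surfaces of genus $g$ with $n_0$ cusps.

\begin{thm}\label{random}
Fix $n_0\geq1$ and $\eps>0$. With $\mathbb P_{g,n_0}$-probability $1-O_{n_0,\eps}(1/g)$, the surface $\Gamma\backslash\HH$ satisfies
$$\limsup_{X\to\infty}\ \sup_{y\geq0}\left|\frac{\#\{n\leq X\mid|\lambda_f(n)|>\sigma_fy\}}{X}-e^{-y^2}\right|\leq\eps$$
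at every cusp, for all even $k\geq4$ and all non-zero $f\in\mathcal S_k(\Gamma)$.
\end{thm}

\begin{remark}
Here $X\to\infty$ on a fixed surface, and only afterwards $g\to\infty$. On a given surface we obtain finitely many moments, so we do not prove the Gaussian law with $\eps=0$ for any single group. The same type of limit appears in the random surface analogue of Selberg's eigenvalue conjecture \cite{AM}, \cite{HHMTWZ}.
\end{remark}

\section{Preliminaries and Background}
We collect here what we need on deformations, random surfaces and oscillatory integrals. We write $d(\cdot,\cdot)$ and $dv$ for hyperbolic distance and area, $c(\gamma)$ for the lower-left entry of $\gamma$, and $j(\gamma,z)$ for the usual automorphy factor. By Shimizu's lemma, $\gamma\in\Gamma$ is either an integer translation or satisfies $|c(\gamma)|\geq1$. The symbol $\partial^\iota$ denotes any partial derivative of order $\iota$.

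\subsection{Background on quasiconformal deformations}\label{qc}
We refer to \cite{AB} and \cite{Ahl} for this material. All Beltrami differentials are extended from $\HH$ to $\C$ by $\mu(\bar z)=\overline{\mu(z)}$.

Fix a group $\Gamma_0$ as above. Choose smooth invariant Beltrami differentials $\mu_1,\ldots,\mu_D$, compactly supported on $\Gamma_0\backslash\HH$, which give a real basis of the tangent space to Teichm\"uller space. For small $t\in\C^D$ let $H_t$ be the quasiconformal map with dilatation $\sum t_i\mu_i$ fixing $0,1,\infty$. It depends holomorphically on $t$ and commutes with $z\mapsto z+1$. For real $t$ it commutes with complex conjugation, and $t\mapsto\Gamma_t=H_t\Gamma_0H_t^{-1}$ is a smooth chart of Teichm\"uller space.

We fix a ball $\mathcal B\subset\R^D$ around $0$ so small that $H_t$ is $2$-bi-Lipschitz on $\HH$ for $t\in2\mathcal B$. This is possible by smoothness on the compact part of the surface, and by the maximum principle near the cusps, where $H_t$ is conformal. In particular, if $\Gamma_0$ is $2R$-tangle-free then these $\Gamma_t$ are $R$-tangle-free. Given $s\in2\mathcal B$, we put $h_t=H_t\circ H_s^{-1}$.

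\begin{lemma}\label{motion}
Let $N$ be large, $L=\log N$, $|t-s|\leq L^{-2}$ and $|z-z'|\leq N^{10}$. Then
$$\partial_t^\iota(h_tz-h_tz')\ll_\iota(|z-z'|+N^{-10})L^\iota.$$
If also $|z-z'|\geq N^{-10}$, then $h_tz-h_tz'=(z-z')(1+O(1/L))$.
\end{lemma}
\begin{proof}
The function $\phi(t)=h_tz-h_tz'$ is constant if $z-z'\in\Z$, and otherwise it omits the values $0$ and $1$. Landau's theorem gives $\nabla\log\phi\ll1+|\log|\phi||$ on a fixed complex ball around $s$. We integrate this over $|t-s|\leq1/L$ and apply Cauchy's estimates.
\end{proof}

The infinitesimal deformation attached to a bounded $\mu$ is the continuous solution
\begin{equation}\label{V}
V_\mu(x)=-\frac1\pi\int_\C\mu(z)\frac{x(x-1)}{z(z-1)(z-x)}\,d^2z
\end{equation}
of $\bar\partial V=\mu$, which is $o(|x|^2)$ at infinity. If $\mu$ is $\Gamma_s$-invariant, then $V_\mu|_\R$ depends only on the tangent vector defined by $\mu$. Hence, with $W(x)=\nabla_th_t(x)|_{t=s}$, we have
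\begin{equation}\label{VW}
V_\mu|_\R=\mathbf v\cdot W\quad\text{for some }\mathbf v\in\R^D\text{ with }|\mathbf v|\ll\|\mu\|_\infty,
\end{equation}
uniformly in $s$. Up to constants, these functions are the real parts of the Eichler integrals $\sum a(n)n^{-3}e(nx)$ of the cusp forms of weight $4$, although we only use (\ref{V}) and (\ref{VW}).

\subsection{Random surfaces}
The following is proved as in \cite{MT}, where closed surfaces are treated.

\begin{lemma}\label{WP}
A surface is $R$-tangle-free with $\mathbb P_{g,n_0}$-probability $1-O_{n_0,R}(1/g)$.
\end{lemma}
\begin{proof}
Two non-commuting geodesic loops of length at most $R$ form a graph. A spanning tree together with two suitable edges has fundamental group with non-abelian image in the free group $\Gamma$, so this fundamental group injects. We thicken this subgraph and straighten its boundary. For large $g$ we obtain a simple multicurve of length at most $4R$, with at most three components, which cuts the surface into one piece of Euler characteristic $-1$ and $r\in\{1,2,3\}$ further pieces, of types $(g_i,n_i)$.

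By Mirzakhani's integration formula and the bound $V_{g,n}(\mathbf L)\leq e^{\sum L_i/2}V_{g,n}$ for Weil--Petersson volumes \cite{Mir}, the expected number of such multicurves is $\ll\sum\prod_iV_{g_i,n_i}/V_{g,n_0}$, summed over the types. By \cite{MZ} we have $V_{g,n}\asymp_nM!\,(4\pi^2)^M(g+1)^{-1/2}$, where $M=2g-3+n$. The numbers $M_i=2g_i-3+n_i\geq0$ add up to $M-r$, where now $n=n_0$. Thus $\sum\prod_iM_i!\ll(M-r)!$, and since $\prod_i(g_i+1)\gg g$ the expectation is $O(1/g)$.
\end{proof}

\subsection{Non-stationary phase}
Let $\Psi$ be real, and suppose that on the compact support of $\phi$ we have $|\nabla\Psi|\gg\Lambda$, $\partial^\iota\Psi\ll\Lambda Y^{\iota-1}$ for $\iota\geq2$, and $\partial^\iota\phi\ll Y^\iota$ for $\iota\geq0$. Then repeated integration by parts gives, for every $C>0$,
\begin{equation}\label{phase}
\int\phi\,e(\Psi)\ll_C\operatorname{vol}(\operatorname{supp}\phi)\,(Y/\Lambda)^C.
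\end{equation}

\section{On the additive relations between Eichler integrals}
In this section we count the tuples on which a sum $\sum\pm V_\mu(x_i)$ is nearly constant for all $\mu$, proceeding one scale at a time. Let $0<\alpha\leq1/10$ and $m\geq2$. Let $K$ be an integer which is large in terms of $\alpha$ and $m$, and put $A=K^\alpha$. Let $R'\geq30\log K$, and assume that $\Gamma$ is $(R'+3\log K)$-tangle-free. In the four lemmas below, implied constants depend only on $\alpha$ and $m$.

\subsection{Thick and thin cells}
Put $\rho_l=K^{-l}$ and $z_l(x)=x+\ii\rho_l$. The {\it cells} of level $l$ are the $K^l$ half-open intervals of length $\rho_l$ which partition $[0,1)$, so that each cell has $K$ {\it children}. A {\it box} is a product of $m$ cells of the same level. To keep track of the cusps and the short geodesics we use the height function (in the spirit of \cite{EMM})
$$w(z)=\max\left(1,\ \max_{\gamma\neq1}\frac{\sinh(R'/2)}{\sinh(d(z,\gamma z)/2)}\right).$$
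Note that $\log w$ is $1$-Lipschitz. For a cell $J$ of level $l$ with midpoint $x_J$ we put $w_J=w(z_l(x_J))$. Then $w_{[0,1)}\ll e^{R'}$. We call $J$ {\it thick} if $w_J=1$ and {\it thin} otherwise. If $x$ lies in a thick cell of level $l$, then every $\gamma\neq1$ moves $z_l(x)$ by at least $R'-1$.

\begin{lemma}\label{thin}
For $y>0$, a cell $I$ has $O((K/y)^{1/2})$ thin children $J$ with $w_J\geq yw_I$.
\end{lemma}
\begin{proof}
Let $z_I,z_J$ be the points defining $w_I,w_J$. The elements which move some $z_J$ by less than $R'$ move $z_I$ by at most $R'+3\log K$. So they are powers of a single element $\gamma$, and $\gamma$ realizes $w_J$ for every thin child. We have $\sinh(d(z,\gamma z)/2)=|P(z)|/(2\Im z)$ for a polynomial $P$ of degree at most two with real roots. Hence the children in question satisfy $|P(z_J)|\leq|P(z_I)|/(Ky)$.

We may assume that $Ky\geq16$. Then $|z_J-\zeta|\leq(Ky)^{-1/2}|z_I-\zeta|$ for a root $\zeta$. This forces $|z_I-\zeta|\ll|I|$, and so $|z_J-\zeta|\ll(K/y)^{1/2}|J|$. Since also $|z_J-\zeta|\geq|J|$, the result follows.
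\end{proof}

\subsection{Localized vector fields}
Let $x$ lie in a thick cell of level $l$. We say that $x$ {\it follows} $x'$ {\it via} $\gamma\in\Gamma$ at level $l$, and write $x\to x'$, if
\begin{equation}\label{follow}
\begin{gathered}
|j(\gamma,x)|\leq A,\qquad|c(\gamma)|\rho_l\leq A,\qquad|\gamma^{-1}x'-x|\leq A\rho_l,\\
d(\gamma z_l(x),z_l(x'))\leq10\log K.
\end{gathered}
\end{equation}

\begin{lemma}\label{arrows}
(i) Fix a cell $I$ of level $l-1$ and a cell $J'$ of level $l$. All relations $x\to x'$ at level $l$ with $x\in I$ and $x'\in J'$ are via the same $\gamma$, and the points $x$ which occur lie in $O(A^4)$ children of $I$.

(ii) Suppose that at level $l$ we have $x\to x'$ via $\gamma$, and also $x'\to x$. Then the second relation is via $\gamma^{-1}$, and $|j(\gamma,x)|\geq1/(2A^2)$. Furthermore $x\to x'$ via $\gamma$ at every level $l'<l$ at which the cell of $x$ is thick and $|c(\gamma)|\rho_{l'}\leq A$.
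\end{lemma}
\begin{proof}
{\it (i)} If $\gamma_1,\gamma_2$ occur, then $\gamma_1^{-1}\gamma_2$ moves $z_l(x)$ by at most $25\log K$, so it is trivial. On $[x-A\rho_l,x+A\rho_l]$ we have $|j(\gamma,\cdot)|\leq2A^2$. Thus $\gamma$ maps this interval onto an arc of length $\gg\rho_l/A^3$ which meets $J'$. At most $O(A^3)$ such arcs can be pairwise disjoint, and the claim follows.

{\it (ii)} The first claim holds by thickness, as in {\it (i)}. Hence $|\gamma x-x'|\leq A\rho_l$, and
$$|j(\gamma,x)|^{-1}=|j(\gamma^{-1},\gamma x)|\leq|j(\gamma^{-1},x')|+|c(\gamma)|A\rho_l\leq2A^2.$$
For $z=z_{l'}(x)$ we get $\Im\gamma z\geq\rho_{l'}/(2A^2)$ and $|\gamma z-\gamma x|\leq4A^4\rho_{l'}$. This gives the last condition of (\ref{follow}) at level $l'$, and the others are clear.
\end{proof}

\begin{lemma}\label{field}
Let $x$ lie in a thick cell of level $l$. There is an invariant $\mu$ with $\|\mu\|_\infty\ll1$, and for each cell $I$ of level $l-1$ a polynomial $P_I$ of degree at most two, such that for $x'\in I$ we have
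$$V_\mu(x')=P_I(x')+O\left(\frac{\rho_l\log K}{A}\right)+\begin{cases}\rho_l&\text{if }x'=x,\\0&\text{if $x$ does not follow $x'$.}\end{cases}$$
\end{lemma}
\begin{proof}
Write $\rho=\rho_l$, $z_0=z_l(x)$ and $B=\lceil4/\alpha\rceil$. Let $\phi$ be smooth, real, supported in $|z-\ii|\leq1/2$ and equal to $1$ near $\ii$. Put
$$X_0(z)=\frac{1-\phi(z)-\phi(\bar z)}{(1+z^2)^B},\qquad X(z)=\rho X_0\left(\frac{z-x}{\rho}\right),\qquad X_\gamma(\gamma z)=\gamma'(z)X(z).$$
We take the Poincar\'e series $\mu=\sum_{\gamma\in\Gamma}\bar\partial X_\gamma$. In $\HH$ the term $\bar\partial X_\gamma$ is supported within distance $\log2$ of $\gamma z_0$. These supports are disjoint by thickness, so $\|\mu\|_\infty\ll1$. We split the terms into three classes, and note that the kernel in (\ref{V}) equals $1/(z-x')$ up to an affine function of $x'$.

The terms with $|\gamma z_0-x_I|>K^3\rho$ are supported in $|z-x_I|\geq K^3\rho/2$. Subtracting the tangent line at $x_I$ leaves the kernel $(x'-x_I)^2(z-x')^{-1}(z-x_I)^{-2}$. So they contribute an affine function plus $O(\rho/K)$.

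The remaining terms with $\Im\gamma z_0<\rho/A$ are supported in $|z-x_I|\leq2K^3\rho$, $|\Im z|\leq2\rho/A$. Integrating $1/|z-x'|$ over this set shows that they contribute an affine function plus $O(\rho A^{-1}\log K)$.

Any other $\gamma$ satisfies all conditions of (\ref{follow}) except perhaps the third, for every $x'\in I$. By thickness there is at most one such $\gamma$. By Liouville's theorem it contributes $X_\gamma(x')$ plus a polynomial of degree at most two. If $x'=x$, then $\gamma=1$ and $X(x)=\rho$. If $x$ does not follow $x'$, then $y=\gamma^{-1}x'$ satisfies $|y-x|>A\rho$, and
$$\gamma'(y)=\frac{\rho}{|z_0-y|^2}\cdot\frac{|\gamma z_0-x'|^2}{\Im\gamma z_0}\leq K^7.$$
Hence $|X_\gamma(x')|\leq\rho K^7A^{-2B}\leq\rho/K$.
\end{proof}

\subsection{Counting resonant boxes}
Fix a partition of $\{1,\ldots,m\}$ into {\it blocks}, signs $\epsilon_i=\pm1$, and real weights $\omega_i$ with $1/4\leq|\omega_i|\leq4$. We call $Z\subset[0,1)^m$ {\it $\delta$-resonant} if
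\begin{equation}\label{resonant}
\Big|\sum_{i\in G}\epsilon_i(x_i-x_i')\Big|\leq\delta,\qquad\Big|\sum_{i=1}^m\omega_i\big(V_\mu(x_i)-V_\mu(x_i')\big)\Big|\leq\delta\|\mu\|_\infty
\end{equation}
for all $\mathbf x,\mathbf x'\in Z$, all blocks $G$ and all bounded invariant $\mu$. For a box $\mathbf J=J_1\times\cdots\times J_m$ we put
$$w(\mathbf J)=\prod_iw_{J_i}^{\beta},\qquad\beta=\frac12-\frac1{2m}.$$
We call $\mathbf x$ {\it perfect} at level $l$ if all its cells of that level are thick, each $i$ has exactly one index $\pi(i)\neq i$ with $x_i\to x_{\pi(i)}$, and $\pi$ is an involution.

\begin{lemma}\label{step}
Let $\mathbf I$ be a box of level $l-1$ and let $Z\subset\mathbf I$ be $\rho_{l+1}$-resonant. Then the boxes $\mathbf J$ of level $l$ which meet $Z$ satisfy
$$\sum_{\mathbf J}w(\mathbf J)\leq A^{5m}K^{m/2}w(\mathbf I).$$
If no point of $Z$ is perfect at level $l$, then the right-hand side can be multiplied by $K^{-1/(2m)}$.
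\end{lemma}
\begin{proof}
Fix $i$. Call a thick child of $I_i$ {\it exceptional} if it contains the coordinate $x_i$ of some $\mathbf x\in Z$ such that $x_i$ follows no $x_{i'}$ with $i'\neq i$. We claim that there are $O(A^4)$ exceptional children.

Suppose not, and choose such a point for each of them. By Lemma \ref{arrows}(i), the coordinates of any one chosen point are followed by the $i$th coordinates of only $O(A^4)$ others. So we can select $\mathbf x^1,\ldots,\mathbf x^{2m+2}$ among them such that $x_i^r$ follows no coordinate of $\mathbf x^{r'}$ for $r\neq r'$. Let $\mu^r$ be given by Lemma \ref{field} for the point $x_i^r$. By (\ref{resonant}), the sum $\sum_{i'}\omega_{i'}V_{\mu^r}(x_{i'}^{r'})$ equals $C_r+O(\rho_l/K)$ with $C_r$ independent of $r'$. Therefore
$$C_r-\sum_{i'=1}^mP_{r,i'}(x_{i'}^{r'})=\omega_i\rho_l\big(\delta_{r,r'}+O(A^{-1}\log K)\big)$$
for certain polynomials $P_{r,i'}$ of degree at most two. As a matrix in $(r,r')$, the left-hand side has rank at most $2m+1$, while the right-hand side is invertible. This proves the claim.

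We now sort the points of $Z$ according to the following data.
\begin{itemize}
\item The set $T$ of indices with $J_i$ thin.
\item For $i\in T$, the dyadic range $[y_i,2y_i)$ containing $w_{J_i}/w_{I_i}$.
\item For $i\notin T$, either an arrow $i\mapsto i'\neq i$ with $x_i\to x_{i'}$, or the information that $J_i$ is exceptional.
\end{itemize}
There are $O((\log K)^m)$ possible data. Let $N_i\leq K$ be the number of thin children of $I_i$ in the chosen range. By Lemma \ref{thin},
\begin{equation}\label{thinfactor}
N_iy_i^\beta\ll K^\beta N_i^{1/m}\leq K^{1/2+1/(2m)}.
\end{equation}
Suppose that the arrows form $r$ cycles, each necessarily of length at least two. Given the thin cells, we choose one cell in each cycle freely. By the claim and Lemma \ref{arrows}(i), there are then $O(A^4)$ choices for each remaining thick cell in turn. This gives $O(A^{4m}K^r)$ choices of the thick cells. We bound the contribution of the data to $\sum w(\mathbf J)/w(\mathbf I)$, omitting the factor $O(A^{4m})$.

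{\bf Case 1:} $T$ is empty. We get $K^r\leq K^{m/2}$. For a point which is not perfect, the data can be chosen so that the arrows do not form an involution of all the indices. Then $r\leq(m-1)/2$.

{\bf Case 2:} Some arrow ends in $T$. Then $r\leq(m-|T|-1)/2$, and (\ref{thinfactor}) gives $K^{(m-1)/2+|T|/(2m)}\leq K^{m/2-1/(2m)}$.

{\bf Case 3:} $T$ is non-empty and no arrow ends in $T$. We choose the thick cells first, and we choose last the thin cell with the largest $N_i$. By the first condition of (\ref{resonant}) it has only $O(1)$ possible positions. So by (\ref{thinfactor}) we get at most
$$K^{(m-|T|)/2+\beta|T|}\,\frac{\prod_{i\in T}N_i^{1/m}}{\max_{i\in T}N_i}\leq K^{m/2-1/(2m)}.$$

Summing over the data proves the lemma, as $K$ is large.
\end{proof}

A {\it proper matching} is a partition of $\{1,\ldots,m\}$ into pairs, each consisting of two indices of opposite sign in the same block. Assuming that one exists, we let $\Delta(\mathbf x)$ be the minimum over all proper matchings of the largest distance in $\R/\Z$ between two matched coordinates. The tuples with $\Delta(\mathbf x)=0$ meet about $K^{mb/2}$ boxes of level $b$. The next result says that a resonant set staying away from them is smaller by a power.

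\begin{prop}\label{count}
Let $0<\eta'<1$, $c_0=\eta'/(80m^2)$ and $\alpha\leq c_0/(10m)$. Assume that $K$ and $R'/\log K$ are large in terms of $m,\eta',\alpha$. If $Z$ is $\rho_{b+1}$-resonant and $\Delta\geq K^{-(1-\eta')b}$ on $Z$, then the boxes of level $b$ which meet $Z$ satisfy
$$\sum_{\mathbf J}w(\mathbf J)\ll_{m,K,R'}K^{(m/2-c_0)b}.$$
\end{prop}
\begin{proof}
Put $\kappa=\eta'/(20m)$. We first consider the points which fail to be perfect at $\kappa b$ or more of the levels $1,\ldots,b$. Fixing the set of these levels and iterating Lemma \ref{step}, we see that they contribute
$$\ll(2A^{5m})^bK^{mb/2-\kappa b/(2m)}\leq K^{(m/2-c_0)b}.$$

The other points are perfect at most levels, and for them we use the first condition of (\ref{resonant}). At a perfect level we have an involution $\pi$ and unique elements $\gamma_i$ such that $x_i\to x_{\pi(i)}$ via $\gamma_i$. List the perfect levels in increasing order, and divide the list into maximal runs on which $\pi$ and the $\gamma_i$ are constant. Let $a_r\leq b_r$ be the first and last level of the $r$th run, where $1\leq r\leq E$, and put $b_0=0$.

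Call an index $i$ {\it special} for the $r$th run if $|c(\gamma_i)|\geq K^{b_{r-1}}$, or if $c(\gamma_i)=0$ and $i,\pi(i)$ have equal signs or lie in different blocks. For $r\geq2$, some relation $x_i\to x_{\pi(i)}$ via $\gamma_i$ of the $r$th run fails at level $b_{r-1}$. By Lemma \ref{arrows}(ii) and (\ref{follow}), this index satisfies
\begin{equation}\label{fresh}
AK^{b_{r-1}}<|c(\gamma_i)|\leq AK^{a_r},
\end{equation}
so it is special. If the first run has no special index, then $\Delta(\mathbf x)\leq A\rho_{b_1}$, and hence $b_1\leq(1-\eta')b+1$.

Next we bound the number of runs. The elements in (\ref{fresh}) are different for different runs. Suppose that two of them, $\gamma$ and $\gamma'$, belong to the same pair $(i,\pi(i))$ and to runs $r<r'$. By (\ref{follow}), $\gamma^{-1}\gamma'$ moves $z_{a_r}(x_i)$ by at most $(20+2(a_{r'}-a_r))\log K$. As $R'/\log K$ is large, thickness gives $a_{r'}-a_r\geq m^2/\kappa$. Consequently
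\begin{equation}\label{gaps}
E\leq\kappa b+O(1),\qquad(b-b_E)+\sum_{r=1}^E(a_r-b_{r-1})\leq2\kappa b+O(1).
\end{equation}

Now fix the numbers $a_r,b_r$, the involutions, and a special index for each run which has one. There are at most $C^b$ choices, with $C$ depending only on $m$. Given the box of level $b_{r-1}$, there are at most $K^{m(a_r-b_{r-1})}$ boxes of level $a_r$. Each of them determines the $\gamma_i$ by Lemma \ref{arrows}(i). By Lemma \ref{arrows}(ii) we have $x_{\pi(i)}=\gamma_ix_i+O(A\rho_{b_r})$, and $\gamma_i$ is $4A^4$-Lipschitz on the possible values of $x_i$. So at level $b_r$ the cell of $x_i$ leaves $O(A^4)$ choices for the cell of $x_{\pi(i)}$, and each pair has $O(A^4K^{b_r-a_r})$ positions.

We choose the pair containing the special index $i$ last. Condition (\ref{resonant}) for the block of $\pi(i)$ then confines $\gamma_ix_i+\epsilon x_i$ to an interval of length $O(A\rho_{b_r})$, for a fixed $\epsilon\in\{0,\pm1\}$. If $c(\gamma_i)=0$, then $\epsilon\neq-1$ and $x_i$ lies in $O(A)$ cells. Otherwise the function $\gamma_ix+\epsilon x$ has second derivative of size at least $2K^{b_{r-1}}/A^3$ on the two intervals where $0<|j(\gamma_i,x)|\leq A$. So $x_i$ lies in $O(A^2K^{(b_r-b_{r-1})/2})$ cells. Thus each box of level $b_{r-1}$ leads to at most
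$$A^{5m}K^{m(a_r-b_{r-1})}K^{(m-1)(b_r-b_{r-1})/2}$$
boxes of level $b_r$. For a first run without a special index, there is an extra factor $K^{b_1/2}\ll K^{(1-\eta')b/2}$.

Finally, each box of level $b_E$ has thick cells, so it contains $K^{m(b-b_E)}$ boxes of level $b$, each with $w(\mathbf J)\leq K^{m\kappa b}$. By (\ref{gaps}) the total is
$$\ll C^bK^{(m-1)b/2+(1-\eta')b/2+4m\kappa b}\leq K^{(m/2-\eta'/4)b},$$
which suffices.
\end{proof}

\section{On the distribution of the Fourier coefficients}
We now prove Theorem \ref{moments} and Theorem \ref{random}. Fix $q\geq1$ and put
$$m=4q,\qquad\eta=\frac1{2m},\qquad\eta'=\frac\eta5,\qquad\theta=\frac{c_0\eta}{100m},\qquad\alpha=\frac\theta5,$$
with $c_0$ as in Proposition \ref{count}. Fix an even integer $p\geq1/\theta$. Choose $K$ and $R'$ such that Proposition \ref{count} holds for $m$-tuples and Lemma \ref{step} holds for $p$-tuples. Then $R=R'+3\log K$ depends only on $q$. Let $\Gamma_0$ be $2R$-tangle-free and let $\mathcal B$ be as in Section \ref{qc}. From now on implied constants may depend on all these choices, on $k$ and on the test functions. We let $N$ be a large power of $2$ and put $L=\log N$. {\it Negligible} means $O_C(N^{-C})$ for every $C$.

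\subsection{Reduction to exponential sums}
Fix a smooth non-zero $\psi\geq0$ supported in $(1,2)$. For $f\in\mathcal S_k(\Gamma_t)$ and $F(z)=(\Im z)^{k/2}f(z)$ we put
$$S(n)=N^{-1/2}\int_{\Gamma_\infty\backslash\HH}F(z)\psi(N\Im z)e(-n\Re z)\,dv(z),\qquad n\in\Z,$$
where $\Gamma_\infty$ is the group of integer translations. For $n\geq1$ we have $S(n)=\lambda_f(n)\Omega(n/N)$, with the smooth positive function
$$\Omega(\xi)=\xi^{(k-1)/2}\int y^{k/2-2}e^{-2\pi\xi y}\psi(y)\,dy.$$

Let $\mathcal F$ be the Dirichlet domain of $\Gamma_0$ centred at $\ii$, and let $\mathcal F_N$ be its part within distance $\theta L/2$ of $\ii$. We fold the integral onto $H_t\mathcal F$ and use the exponential decay of $F$ in the cusps. Up to an error which is negligible for fixed $t$ and $f$, uniformly in $n$, this gives
\begin{equation}\label{unfold}
S(n)=\int_{\mathcal F_N}\tilde F(u)P(u;n,t)\,dv(u).
\end{equation}
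Here $\tilde F$ is $F\circ H_t$ times the Jacobian of $H_t$, which is a bounded function, and
$$P(u;n,t)=N^{-1/2}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_t}\left(\frac{j(\gamma,H_tu)}{|j(\gamma,H_tu)|}\right)^k\psi(N\Im\gamma H_tu)\,e(-n\Re\gamma H_tu)$$
does not involve $f$.

Fix $s\in\mathcal B$ and let $\mathcal B_s$ be the ball $|t-s|\leq L^{-3}$. The weights $w_J$ will refer to $\Gamma_s$. For $u\in\mathcal F_N$, let $\mathcal O_u$ be the set of points $z\in\Gamma_sH_su$ with $0\leq\Re z<1$ and $1/2\leq N\Im z\leq4$. Since $d(H_su,\ii)\leq\theta L+O(1)$, a hyperbolic unit ball contains $O(N^\theta)$ of these points. By Lemma \ref{motion}, for $t\in2\mathcal B_s$ we can write
$$P(u;n,t)=\sum_{z\in\mathcal O_u}a_z(t)e(-nx_z(t)),\qquad x_z(t)=\Re h_tz,\qquad\partial^\iota a_z\ll N^{-1/2}L^\iota.$$
To see the last bound, we note that $2\ii\Im h_tz=h_tz-h_t\bar z$, and that for $c(\gamma)\neq0$ we have $j(\gamma,\zeta)^{-2}=-(\gamma\zeta-\gamma\infty)/(\zeta-\gamma^{-1}\infty)$. All the points involved are moved by $h_t$, and the differences lie between $N^{-2}$ and $N^2$ in modulus, so Lemma \ref{motion} applies.

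For real $\nu$, let $P_J(u;\nu,t)$ be the corresponding sum over the points $z\in\mathcal O_u$ with $\Re z\in J$. For $|J|\geq1/N$ we have
\begin{equation}\label{trivial}
P_J\ll N^{1/2+\theta}|J|,\qquad\int_{1/2}^5|P_J(u;N\xi,t)|^2d\xi\ll N^{2\theta}|J|.
\end{equation}
The second bound is the mean value theorem for exponential sums, since an interval of length $1/N$ contains $O(N^\theta)$ of the $x_z(t)$. We also need a rough bound for a high moment. We obtain it by induction on scales, as in decoupling theory \cite{BD}.

\begin{lemma}\label{rough}
For $u\in\mathcal F_N$ put
$$M_u(t)=\max_J\ (|J|w_J)^{-1/2}\left(\int_{1/2}^5|P_J(u;N\xi,t)|^pd\xi\right)^{1/p},$$
where $J$ runs over the cells of length at least $N^{\theta-1}$. The average of $M_u(t)^p$ over $\mathcal B_s$ is $O(N^{4\theta p})$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the $L^p$-norm in $(\xi,t)$ with respect to a smooth probability density, which is supported in $[1/4,6]\times2\mathcal B_s$, is proportional to a majorant of $[1/2,5]\times\mathcal B_s$, and varies on the scale $L^{-3}$. Let $B_l$ be the maximum of $\|P_J\|/(|J|^{1/2}w_J^{1/2-1/(2p)})$ over the cells of level $l$.

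Let $I$ be a cell of level $l-1$, where $\rho_l\geq N^{\theta-1}$. Expanding $\|P_I\|^p$, we meet phases $N\xi\Phi(t)$ with $\Phi=\sum_{i\leq p}\epsilon_ix_{z_i}$ and $\sum\epsilon_i=0$. Lemma \ref{motion} gives $\partial^\iota\Phi\ll\rho_lL^\iota$. Consider
$$Z=\Big\{\mathbf x\in I^p\ \Big|\ \big|\textstyle\sum\epsilon_ix_i\big|+\big|\sum\epsilon_iW(x_i)\big|\leq c_1\rho_{l+1}\Big\}.$$
By (\ref{VW}) this set is $\rho_{l+1}$-resonant if the constant $c_1>0$ is small enough. Suppose that $(\Re z_i)$ lies in a box of level $l$ which does not meet $Z$. Then $|\Phi|+|\nabla\Phi|\geq c_1\rho_{l+1}-O(L/N)\gg\rho_l$ at $t=s$, and hence $|\Phi|+|\nabla\Phi|\gg\rho_l$ throughout $2\mathcal B_s$. Such terms are negligible by (\ref{phase}) with $\Lambda=N\rho_l$ and $Y=L^3$.

To the other boxes we apply H\"older's inequality and Lemma \ref{step}. This gives $B_{l-1}\leq A^5B_l$ up to a negligible error. At the last level we have $B_l\ll N^{3\theta/2}$ by (\ref{trivial}). Hence $B_l\ll N^{5\alpha+3\theta/2}\leq N^{3\theta}$ for all $l$. As there are $O(N)$ cells and $N\leq N^{\theta p}$, the lemma follows.
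\end{proof}

\subsection{Computation of the moments}
Put $r=N^{\eta-1}$. Let $\chi$ be smooth, even, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and let $\chi_r(x)=\sum_{n\in\Z}\chi((x+n)/r)$. We will compare $|S(n)|^{2q}$ with $q!\,U(n)^q$, where
$$U(n)=\sum_{n'\in\Z}r\widehat\chi(rn')|S(n+n')|^2$$
is a local mean square. Partial summation and (\ref{good}) show that
\begin{equation}\label{U}
U(n)=\sigma_f^2\,\Omega(n/N)^2+o(1)
\end{equation}
uniformly for $N\leq n\leq4N$, since the error term in (\ref{good}) contributes $O(rN^{2/3+\eps})$.

Passing from $|S|^2$ to $U$ inserts the factor $\chi_r(x_z-x_{z'})$ in the expansion of the square. So let $\epsilon_i=1$ for $i\leq q$ and $\epsilon_i=-1$ for $q<i\leq2q$, and put
$$\mathcal K(x_1,\ldots,x_{2q})=1-\sum_{\text{proper matchings}}\ \prod_{\text{pairs }\{i,i'\}}\chi_r(x_i-x_{i'}).$$
For $\varphi$ smooth, real and compactly supported in $(1,4)$, and for $\mathbf u\in\mathcal F_N^{2q}$, we define
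$$\mathcal E(\mathbf u,t)=\frac1N\sum_n\varphi\Big(\frac nN\Big)\sum_{z_i\in\mathcal O_{u_i}}\mathcal K\big((x_{z_i}(t))_i\big)\prod_{i=1}^{2q}a_{z_i}^{(\epsilon_i)}(t)\,e(-n\epsilon_ix_{z_i}(t)),$$
where $a^{(1)}=a$ and $a^{(-1)}=\bar a$. This quantity does not depend on the choice of $s$. By (\ref{unfold}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{reduction}
\frac1N\sum_n\varphi\Big(\frac nN\Big)\big(|S(n)|^{2q}-q!\,U(n)^q\big)\ll_{t,f}\Big(\int_{\mathcal F_N^{2q}}|\mathcal E(\mathbf u,t)|^2dv\Big)^{1/2}+N^{-1}.
\end{equation}

\begin{prop}\label{variance}
The average of $|\mathcal E(\mathbf u,t)|^2$ over $t\in\mathcal B_s$ is $O(N^{-c_0\eta/5})$, uniformly for $s\in\mathcal B$ and $\mathbf u\in\mathcal F_N^{2q}$.
\end{prop}
\begin{proof}
We majorize the average by a smooth one over $2\mathcal B_s$ and expand the square. This gives a sum over $m$-tuples $(z_i)$, whose indices form two blocks $G_1,G_2$, with one factor $\mathcal K$ for each block. Call a tuple {\it paired at level $l$} if, for some proper matching, matched points $\Re z_i$ lie in equal or adjacent cells of level $l$ in $\R/\Z$. Let $a_0$ be minimal with $\rho_{a_0}\leq r/4$. We sort the tuples by the largest level $a\leq a_0$ at which they are paired.

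{\bf The paired tuples.} If $a=a_0$, then the factor $\mathcal K$ of $G_1$ vanishes unless two different pairs lie within $O(r)$ of each other. In that case the tuple consists of at most $m/2-1$ clusters of diameter $O(r)$. So the contribution is
$$\ll r^{1-m/2}(N^{1+\theta}r)^mN^{-m/2}=N^{m\theta+1/4}r\leq N^{-1/2}.$$

{\bf The non-resonant tuples.} Now fix $a<a_0$, and put $b=a+\lfloor\eta L/(4\log K)\rfloor$. Then $\rho_a/\rho_b\asymp N^{\eta/4}$ and $\rho_b\gg N^{3\eta/4-1}$. Whether a tuple belongs to this value of $a$ depends only on its box $\mathbf J$ of level $b$. For $\varrho=1,2$ put $\Phi_\varrho(t)=\sum_{i\in G_\varrho}\epsilon_ix_{z_i}(t)$. Poisson summation turns the two sums over $n$ into integrals over $\xi_1,\xi_2\in(1,4)$ with phase
$$\Psi=-N\xi_1(\Phi_1(t)-n_1)-N\xi_2(\Phi_2(t)-n_2),\qquad n_1,n_2\in\Z.$$
The terms with $\max(|n_1|,|n_2|)>m$ are negligible in total, so we fix $n_1,n_2$. The gradient of $\Psi$ in $(\xi_1,\xi_2,t)$ is $-N\mathbf g$, where
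$$\mathbf g=(\Phi_1-n_1,\ \Phi_2-n_2,\ \xi_1\nabla\Phi_1+\xi_2\nabla\Phi_2).$$
Let $\mathbf g_{\mathbf J}$ be the same expression with each $z_i$ replaced by the midpoint $x_{J_i}$. Lemma \ref{motion} gives $\mathbf g-\mathbf g_{\mathbf J}\ll\rho_bL$. Since the tuple is paired at level $a$, it also gives $\partial^\iota\Phi_\varrho\ll\rho_aL^\iota$ for $\iota\geq1$, and likewise for the midpoints.

We insert the cutoff $\chi(|\mathbf g_{\mathbf J}|^2/(\rho_bL^2)^2)$. Wherever it differs from $1$ we have $|\mathbf g|\gg\rho_b$. The derivatives in $t$ of the factors $\mathcal K$ are $O(L^\iota)$ by Lemma \ref{motion}. So (\ref{phase}) applies to the complementary part with $\Lambda=N\rho_b$ and $Y=N^{\eta/4}L^3$, and this part is negligible.

{\bf The resonant tuples.} Fix $t$ and $\tau=\xi_2/\xi_1\in[1/4,4]$. Put $\omega_i=\epsilon_i$ on $G_1$ and $\omega_i=\tau\epsilon_i$ on $G_2$. A box survives the cutoff only if
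$$\sum_{i\in G_\varrho}\epsilon_ih_t(x_{J_i})-n_\varrho\ll\rho_bL^2\quad(\varrho=1,2),\qquad\sum_i\omega_i\nabla_th_t(x_{J_i})\ll\rho_bL^2,$$
and these conditions do not involve $\xi_1$. We apply (\ref{VW}) to the group $\Gamma_t$. It shows that the points $\mathbf y_{\mathbf J}=(h_t(x_{J_i}))_i$ of the surviving boxes can be divided into $L^{O(1)}$ sets which are $\rho_{b+1}$-resonant for $\Gamma_t$.

Since $\mathbf J$ is not paired at level $a+1$, Lemma \ref{motion} gives $\Delta(\mathbf y_{\mathbf J})\geq\rho_{a+2}\geq K^{-(1-\eta')b}$. By the same lemma, each box of level $b$ contains $O(1)$ of the points $\mathbf y_{\mathbf J}$, and $h_t(z_b(x))$ is at bounded distance from $z_b(h_tx)$. As $h_t$ is $4$-bi-Lipschitz, $w(\mathbf J)$ is therefore comparable to the weight for $\Gamma_t$ of the box containing $\mathbf y_{\mathbf J}$. Proposition \ref{count} now gives
\begin{equation}\label{survive}
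\sum_{\mathbf J\text{ surviving}}w(\mathbf J)\ll L^{O(1)}K^{(m/2-c_0)b}.
\end{equation}

In each surviving box we expand the factors $\mathcal K$ in Fourier series. The coefficients have bounded $\ell^1$-norm, and the frequencies larger than $N/2$ are negligible. The sum over the box then becomes a product of $m$ sums $P_{J_i}$ or their conjugates, at frequencies in $[N/2,5N]$. We take absolute values and integrate over $\xi_1$ by H\"older's inequality. For the cell with the largest weight we use the mean square bound (\ref{trivial}), and for the others the definition of $M(t)=\max_iM_{u_i}(t)$. This is possible since $p\geq2m$, and it gives
$$\ll N^\theta M(t)^{m-1}\rho_b^{m/2}\,\frac{\prod_iw_{J_i}^{1/2}}{\max_iw_{J_i}^{1/2}}\leq N^\theta M(t)^{m-1}\rho_b^{m/2}w(\mathbf J).$$
We sum this using (\ref{survive}), integrate over $\tau$, and average over $t$ by Lemma \ref{rough}, whose proof applies equally to $2\mathcal B_s$. The result is $\ll L^{O(1)}N^{4m\theta}K^{-c_0b}$. Since $K^b\gg N^{\eta/4}$ and $4m\theta=c_0\eta/25$, summing over the $O(L)$ values of $a$ completes the proof.
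\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
Countably many of our charts cover the $2R$-tangle-free groups, for each choice of cusp. It therefore suffices to treat one $q$, one weight $k$ and almost all $t\in\mathcal B$. Covering $\mathcal B$ by balls $\mathcal B_s$ with bounded overlap, we obtain from Proposition \ref{variance} that
$$\sum_{N=2^l}\int_{\mathcal B}\int_{\mathcal F_N^{2q}}|\mathcal E(\mathbf u,t)|^2\,dv\,dt<\infty,$$
the sum being over large $l$. So for almost all $t$ the inner integral tends to $0$, for every $\varphi$ in a countable dense family. For such $t$ and any $f\in\mathcal S_k(\Gamma_t)$, the estimates (\ref{reduction}) and (\ref{U}) give
$$\frac1N\sum_n\varphi\Big(\frac nN\Big)\Omega\Big(\frac nN\Big)^{2q}|\lambda_f(n)|^{2q}\longrightarrow q!\,\sigma_f^{2q}\int\varphi(\xi)\Omega(\xi)^{2q}d\xi.$$
Thus the positive measures $N^{-1}\sum_n|\lambda_f(n)|^{2q}\delta_{n/N}$ converge vaguely on $(1,4)$ to $q!\,\sigma_f^{2q}d\xi$. The limit has no atoms, so the convergence is uniform over the subintervals of $[3/2,3]$. Adding up the ranges $(3N/2,3N]$ proves the theorem.
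\end{proof}

\subsection{Determining the limiting distribution}
It remains to pass from moments to distribution functions.

\begin{proof}[Proof of Theorem \ref{random}]
The exponential law is determined by its moments and has a continuous distribution function. By the Fr\'echet--Shohat theorem, there is therefore $q_0=q_0(\eps)$ with the following property. If the $q$th moment of a probability measure on $[0,\infty)$ is within $1/q_0$ of $q!$ for all $q\leq q_0$, then its distribution function is uniformly within $\eps$ of $1-e^{-y}$.

The Weil--Petersson measure is smooth. So by Lemma \ref{WP}, the conclusion of Theorem \ref{moments} for this $q_0$ holds with probability $1-O_{n_0,\eps}(1/g)$. On such a surface the empirical distribution of $|\lambda_f(n)|^2/\sigma_f^2$ for $n\leq X$ satisfies the moment condition for all large $X$, and the theorem follows.
\end{proof}

\end{document}
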